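# Every submodular perimeter generates a unique curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every translation-invariant, lower semicontinuous, submodular perimeter that is finite on balls and their complements generates a unique level-set flow. The curvature need not be continuous, or even exist on smooth sets. The velocity may depend nonlinearly on it. The Almgren–Taylor–Wang scheme converges to the flow with an explicit rate, through all singularities. For Lipschitz data and any anisotropic perimeter, including the Euclidean and the crystalline ones, the error is $O(h^{1/4})$. Finally, Γ-convergence of the perimeters, with a uniform bound on balls, implies convergence of the flows.

## 1. Introduction

Let $\mathfrak M$ be the class of measurable sets $E\subset\mathbb R^d$, modulo null sets, such that $E$ or $E^c$ is bounded. A *generalized perimeter* is a map $J:\mathfrak M\to[0,\infty]$ such that:

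- **(J1)** $J(\emptyset)=J(\mathbb R^d)=0$, and $J(B_r),J(B_r^c)<\infty$ for all $r>0$;
- **(J2)** $J(E+z)=J(E)$;
- **(J3)** $J(E\cup F)+J(E\cap F)\le J(E)+J(F)$;
- **(J4)** $J(E)\le\liminf J(E_n)$ whenever $|E_n\triangle E|\to0$.

This class contains the one introduced in [CMP15]. Examples are
$$P_\phi(E)=\int_{\partial^*E}\phi(\nu)\,d\mathcal H^{d-1},\qquad \int|E\triangle(E+z)|\,d\mu(z),\qquad \mathcal E_\rho(E)=\frac1{2\rho}\int\operatorname{osc}_{B_\rho(x)}\chi_E\,dx,$$
and their sums. Here $\phi\ge0$ is convex and positively one-homogeneous, and $\mu$ is any measure with $\int\min(1,|z|)\,d\mu<\infty$. We study whether the gradient flow $V=-\kappa_J$ is well posed for every such $J$.

### Previous results

Chambolle, Morini and Ponsiglione [CMP12] considered $\mathcal E_\rho$, whose curvature is discontinuous and is undefined on some smooth sets. For a smoothed energy they proved existence without uniqueness. The best later results are of two kinds.

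*General perimeters with regular curvature.* In [CMP15], existence and subsequential convergence of the Almgren–Taylor–Wang (ATW) scheme [ATW, LS] are proved when the curvature exists on smooth sets and depends continuously on them. Uniqueness requires further hypotheses. The authors point out that crystalline perimeters are excluded, and ask for the weakest continuity assumption, if any, that yields uniqueness of the flow. De Gennaro [DG] treats nonlinear laws under the same hypotheses and leaves the crystalline case open. Stability under convergence of the curvatures is proved in [CDNP].

*Particular perimeters with irregular curvature.* For $P_\phi$ with an arbitrary norm $\phi$, well-posedness and convergence of the scheme are proved in [CMP17, CMNP], for laws that are linear in the curvature and have convex mobility. Giga and Požár [GP] allow nonlinear laws, for piecewise linear $\phi$. The flow of $\mathcal E_\rho$ was recently shown to be well posed in [CMR]. Its anisotropic version, with a compatible mobility, and the limit $\rho\to0$ are treated in [ACM]. These works all rely on a description of the subdifferential of the particular energy by local or nonlocal Cahn–Hoffman fields.

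### What is new

1. Axioms (J1)–(J4) alone give a well-posed flow (Theorem A). For variational curvatures, no continuity assumption is needed. The theorem covers nonlinear laws and nonconvex mobilities, which is new even for $P_\phi$ with general $\phi$.
2. The ATW scheme converges for every $J$ and every choice of minimizers, with a rate (Theorem B). We know of no earlier rate for this scheme past singularities, even for Euclidean mean curvature flow.
3. The flow is stable under Γ-convergence of $J$ (Theorem C).

We treat sets with compact boundary and forcing that is Lipschitz in space and time. For $P_\phi$ and linear laws, [CMNP] is more general in these two respects. We do not claim that the rate is optimal.

### Method

We do not test the evolution with smooth sets. We test it with minimizers of $J(F)-\int_Fg$, which have *variational curvature* $g$ in the sense of [BGT]. The sets produced by an implicit time discretization are then themselves test sets, so any solution can be compared directly with the discrete flow. This transfers to moving sets the strategy of Crandall–Liggett [CL] and Bénilan [Be] for accretive operators, with the distance between sets in place of the norm. The use of distance functions to define geometric flows goes back to Soner [So].

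## 2. Definitions and results

For $E\in\mathfrak M$, let
$$[E]=\{x:\ |E\cap B_r(x)|>0\text{ for all }r>0\}.$$
This set is closed and contains almost every point of $E$. Moreover $[E]\cup[E^c]=\mathbb R^d$. The distance to the empty set is $+\infty$. Fix any function $\Lambda$ with
$$\Lambda(r)\ge1+\max\{J(B_r),J(B_r^c)\}/|B_r|.\tag{1}$$

We write $g\in\partial J(E)$ if $g:\mathbb R^d\to\mathbb R$ is continuous, $J(E)<\infty$, and
$$J(E')\ge J(E)+\int g\,(\chi_{E'}-\chi_E)\,dx\qquad\text{whenever }E'\triangle E\text{ is bounded.}$$

We consider the law
$$V=-\Phi(x,t,\nu,\kappa_J),$$
where $\nu$ is the outer normal and $V$ the outer normal velocity. The function $\Phi:\mathbb R^d\times[0,\infty)\times S^{d-1}\times\mathbb R\to\mathbb R$ satisfies:

- **(Φ1)** $\Phi$ is continuous, nondecreasing in its last variable $\lambda$, and bounded when $\lambda$ is bounded;
- **(Φ2)** $|\Phi(x,t,\nu,\lambda)-\Phi(x',t',\nu,\lambda)|\le\ell(|x-x'|+|t-t'|)$ for some $\ell\ge0$;
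- **(Φ3)** for each $M$, the truncation $\Phi_M=\max(-M,\min(\Phi,M))$ is continuous in $\nu$ uniformly with respect to all variables.

The main case is $\Phi=\lambda$. Another example is $\psi(\nu)G(\lambda)+b(x,t,\nu)$, with $\psi>0$ continuous, $G$ continuous and nondecreasing, and $b$ bounded and Lipschitz.

Complements move according to the *dual data*
$$\check J(E)=J(E^c),\qquad\check\Phi(x,t,\nu,\lambda)=-\Phi(x,t,-\nu,-\lambda).$$
These satisfy the same hypotheses, with the same $\Lambda$ and $\ell$. Also $g\in\partial J(E)$ if and only if $-g\in\partial\check J(E^c)$. Every statement below therefore has a dual version.

Write $D^-a(t)=\limsup_{t'\uparrow t}\frac{a(t)-a(t')}{t-t'}$.

**Definition.** A closed set $K\subset\mathbb R^d\times[0,\infty)$, with time slices $K(t)$, is a *subflow* if the following hold.

- **(S1)** Each $(x,t)\in K$ with $t>0$ is a limit of points $(x_n,t_n)\in K$ with $t_n<t$.
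- **(S2)** Let $g\in\partial J(F)$ and $a(t)=\operatorname{dist}(K(t),[F^c])$. If $t>0$ and $0<a(t)<\infty$, there are $x\in K(t)$ and $y\in[F^c]$ with $|y-x|=a(t)$ and
$$D^-a(t)\ge\Phi\Big(x,t,\frac{y-x}{|y-x|},g(y)\Big).$$

A *dual subflow* is a subflow for $(\check J,\check\Phi)$. A continuous function $u$ on $\mathbb R^d\times[0,\infty)$ is a *solution* if, for every $s\in\mathbb R$, the set $\{u\ge s\}$ is a subflow and $\{u\le s\}$ is a dual subflow.

Condition (S2) says that a set inside $F$ recedes from $\partial F$ at least as fast as the curvature of $F$ prescribes. Section 8 compares this notion with classical and viscosity solutions.

Throughout, $u_0$ is continuous and constant outside a compact set, and $\omega(r)=\sup_{|x-y|\le r}|u_0(x)-u_0(y)|$.

**Theorem A (well-posedness).**

(i) *If $K$ is a subflow, $H$ is a dual subflow, and $K(0)$ or $H(0)$ is compact, then*
$$\operatorname{dist}(K(t),H(t))\ge e^{-\ell t}\operatorname{dist}(K(0),H(0))\qquad\text{for all }t\ge0.$$

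(ii) *There is exactly one solution $u$ with $u(\cdot,0)=u_0$. It depends monotonically on $u_0$ and satisfies $|u(x,t)-u(y,t)|\le\omega(e^{\ell t}|x-y|)$. The set $\{u\ge s\}$ is the largest subflow $K$ with $K(0)\subset\{u_0\ge s\}$.*

For the next theorem let $\Phi=\psi(\nu)(\lambda-f(x,t))$, where $\psi$ is any norm and $f$ is bounded and Lipschitz. Let $\psi^\circ$ be the dual norm, and set
$$d_E=\operatorname{dist}_{\psi^\circ}(\cdot,[E])-\operatorname{dist}_{\psi^\circ}(\cdot,[E^c]).$$
The ATW scheme with time step $h$ takes for $E_m$ any minimizer of
$$J(E)+\frac1h\int_{E\triangle E_{m-1}}|d_{E_{m-1}}|\,dx-\int f(x,mh)(\chi_E-\chi_{E_{m-1}})\,dx\tag{2}$$
among sets with $E\triangle E_{m-1}$ bounded. If $E_{m-1}$ is $\emptyset$ or $\mathbb R^d$, it takes $E_m=E_{m-1}$.

**Theorem B (error estimate).** *For each $T>0$ there is $C=C(T,\psi,f)$, independent of $J$, with the following property. Suppose that $0<r\le1/4$ and $C\Lambda(r)\sqrt h\le r$. Let $E_0\in\mathfrak M$ satisfy $\{u_0>s\}\subset E_0\subset\{u_0\ge s\}$. Then every ATW sequence starting from $E_0$ satisfies, for $mh\le T$,*
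$$\{u(\cdot,mh)>s+\omega(Cr)\}\subset E_m\subset\{u(\cdot,mh)\ge s-\omega(Cr)\}.$$

In particular, if $|\{u(\cdot,t)=s\}|=0$, then $E_{\lfloor t/h\rfloor}\to\{u(\cdot,t)>s\}$ in $L^1$ as $h\to0$. Our solution also coincides with any previously defined one that is known to be the limit of this scheme.

If $u_0$ is Lipschitz and $\Lambda(r)=O(r^{-\alpha})$ as $r\to0$, the error is $O(h^{1/(2+2\alpha)})$. This gives:

| Perimeter | Error |
|---|---|
| $P_\phi$, any $\phi$ | $O(h^{1/4})$ |
| fractional, of order $\gamma\in(0,1)$ | $O(h^{1/(2+2\gamma)})$ |
| $\mathcal E_\rho$ | $O(h^{1/(2+2d)})$ |

**Theorem C (stability).** *Let $J_n$ and $J$ be generalized perimeters satisfying (1) with a common $\Lambda$. Suppose that $J_n$ Γ-converges to $J$ on $\mathfrak M$ with respect to the convergence $|E_n\triangle E|\to0$. Then, for fixed $\Phi$ and $u_0$, the solutions $u_n$ converge to $u$ uniformly on $\mathbb R^d\times[0,T]$ for every $T$.*

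## 3. Variational curvatures

We use the following fact twice.

**(F)** *If $x\in[A]$ and $y\in[B]$, every neighborhood of $y-x$ contains a point $z$ with $|(A+z)\cap B|>0$.*

To see this, put $A'=A\cap B_\varepsilon(x)$ and $B'=B\cap B_\varepsilon(y)$. Then $\int|(A'+z)\cap B'|\,dz=|A'||B'|>0$, and the integrand vanishes outside $B_{2\varepsilon}(y-x)$.

The first lemma replaces the comparison of curvatures at a contact point. Its proof is the usual submodularity argument, combined with (F).

**Lemma 1.** *Let $g\in\partial J(E)$ and $g'\in\partial J(F)$, with $[E]$ or $[F^c]$ compact. For every $z\in[F^c]-[E]$ there are $x\in[E]$ and $y\in[F^c]$ with $y-x=z$ and $g(x)\ge g'(y)$.*

*Proof.* By (F) there are $z_n\to z$ such that the uniformly bounded sets $W_n=(E+z_n)\setminus F$ have positive measure. We have
$$J((E+z_n)\cap F)\ge J(E)-\int_{W_n}g(y-z_n)\,dy,\qquad J((E+z_n)\cup F)\ge J(F)+\int_{W_n}g'(y)\,dy.$$
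Adding and using (J3) gives $\int_{W_n}(g(y-z_n)-g'(y))\,dy\ge0$. Hence some $y_n\in([E]+z_n)\cap[F^c]$ satisfies $g(y_n-z_n)\ge g'(y_n)$. Pass to a convergent subsequence. ∎

**Lemma 2.** *Let $r>0$ and let $g$ be continuous.*

(a) *If $g\in\partial J(E)$ and $x\in[E]$, then $\max_{\overline B_{2r}(x)}g\ge-\Lambda(r)$.*

(b) *If $g<-\Lambda(r)$ outside $B_R$, there is $E\subset B_{R+2r}$ with $g\in\partial J(E)$.*

*Proof.* We first check that $I(A)=J(A)-\int_Ag$ attains its infimum $i$ among the subsets of a given ball. Choose $A_n$ with $I(A_n)\le i+2^{-n}$. By (J3),
$$I(A\cup A')-i\le(I(A)-i)+(I(A')-i).$$
Hence (J4) gives $I(\bigcup_{n\ge k}A_n)\le i+2^{1-k}$. By (J4) again, $\bigcap_k\bigcup_{n\ge k}A_n$ is a minimizer.

(a) Apply this to $\check J$ to find $P\subset B_r$ minimizing $J(P^c)-\Lambda(r)|P|$. The minimum is negative by (1), so $|P|>0$. For any translate $Q=P+z$,
$$J(E\cap Q^c)\ge J(E)-\int_{E\cap Q}g,\qquad J(E\cup Q^c)\ge J(Q^c)-\Lambda(r)|E\cap Q|.$$
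By (J3), $\int_{E\cap Q}(g+\Lambda(r))\ge0$.

Suppose that $g<-\Lambda(r)$ on $\overline B_{2r}(x)$, and pick $p\in[P]$. For all $z$ near $x-p$ we have $g<-\Lambda(r)$ on $P+z$, and so $|E\cap(P+z)|=0$. This contradicts (F).

(b) The proof of (a) compared $E$ only with its subsets. It therefore applies to a minimizer of $I$ among subsets of $B_{R'}$, for any $R'\ge R+2r$, and shows that this minimizer lies in $B_{R+2r}$. So the minimum does not depend on $R'$, and the minimizer is minimal among all bounded sets. ∎

**Lemma 3.** *For all $z\in\mathbb R^d$ and $\delta>0$ there are $F\in\mathfrak M$ and $g\in\partial J(F)$ with $z\in[F^c]\subset\overline B_{2\delta}(z)$ and $g\ge-\Lambda(\delta/4)$.*

*Proof.* Let $r=\delta/4$. Choose a continuous $g\ge-\Lambda(r)$ that equals $-\Lambda(r)$ on $B_r$ and exceeds $\Lambda(r)$ outside $B_{2r}$. The dual of Lemma 2(b) gives $F$ with $g\in\partial J(F)$ and $F^c\subset B_\delta$. If $F=\mathbb R^d$, then $J(B_r^c)\ge\Lambda(r)|B_r|$, contrary to (1). Thus $[F^c]\ne\emptyset$, and we translate $F$ and $g$. ∎

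## 4. Discrete flows

Fix parameters $0<h\le1$, $\varepsilon\ge0$ and $L\ge M>0$. A pair $(E',g)$ with $g\in\partial J(E')$ is a *step from $E$ at time $t$* if the following hold for all $\nu\in S^{d-1}$ and $|v|\le M$.

- **(C+)** If $x\in[E']$ and $\Phi(x,t,\nu,g(x))\ge v$, there is $x'\in[E]$ with $|x'-x|\le Lh$ and $(x'-x)\cdot\nu\ge h(v-\varepsilon)$.
- **(C−)** If $y\in[E'^c]$ and $\Phi(y,t,\nu,g(y))\le v$, there is $y'\in[E^c]$ with $|y'-y|\le Lh$ and $(y'-y)\cdot\nu\le h(v+\varepsilon)$.

A *chain* is a finite or infinite sequence $E_0,(E_1,g_1),(E_2,g_2),\dots$ in which $(E_m,g_m)$ is a step from $E_{m-1}$ at time $t_m=mh$. The pairs $(E_m^c,-g_m)$ then form a chain for the dual data.

If $r>0$, $|\nu|=1$ and $|\xi|\le Lh$, the inequality $|p|\le(|p|^2+r^2)/(2r)$ gives
$$|r\nu+\xi|\le r+\xi\cdot\nu+\frac{L^2h^2}{2r}.\tag{3}$$

**Lemma 4.** *In the setting of Theorem B, problem (2) has a minimizer. For every $M$, each ATW sequence is a chain with $\varepsilon=0$ and $L=M\max_{S^{d-1}}\psi/\min_{S^{d-1}}\psi$.*

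*Proof.* Write $E=E_{m-1}$. If $E$ is $\emptyset$ or $\mathbb R^d$, take $g_m=0$. Otherwise, minimality in (2) means that $g_m=f(\cdot,t_m)-d_E/h$ belongs to $\partial J(E_m)$. Such a set exists by Lemma 2(b) or its dual.

The hypothesis of (C+) reads $d_E(x)\le-hv/\psi(\nu)$. If $v>0$, then $[E]$ contains the closed $\psi^\circ$-ball of radius $hv/\psi(\nu)$ about $x$. This ball contains a point $x'$ with $(x'-x)\cdot\nu=hv$. If $v\le0$, some $x'\in[E]$ has $\psi^\circ(x'-x)\le h|v|/\psi(\nu)$, and so $(x'-x)\cdot\nu\ge hv$. In both cases $|x'-x|\le Lh$. Condition (C−) is dual. ∎

For general $\Phi$ we construct steps by a selection argument. The parameter $\sigma$ below is needed only for Theorem C.

**Lemma 5.** *Given $M>0$ and $0<\varepsilon\le1$, there is $L=L(\Phi,M,\varepsilon)\ge M$ with the following property. Let $h\le1$, $t\ge0$ and $E\in\mathfrak M$. Then there are $\sigma_0>0$, a ball $B$, and a continuous function $g$ constant outside $B$, such that for all $\sigma\in[0,\sigma_0]$:*

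- *some $E'$ with $E'\triangle E\subset B$ satisfies $g+\sigma\in\partial J(E')$;*
- *for every $E'$ with $g+\sigma\in\partial J(E')$, the pair $(E',g+\sigma)$ is a step from $E$ at time $t$.*

*The objects $\sigma_0,B,g$ depend on $J$ only through $\Lambda$.*

*Proof.* Let $\eta=\varepsilon/2$ and $\Psi(x,\nu,\lambda)=\Phi_M(x,t,\nu,\lambda)$. By (Φ3) there is $L_0\ge0$, independent of $x,t,\lambda$, with
$$\Psi(x,\nu,\lambda)-\Psi(x,\nu',\lambda)<\eta+L_0|\nu-\nu'|.$$
Put $k=2(L_0+M)$, $L_1=k+M+1$ and $L=L_1+1$. Define two sets of pairs $(x,\lambda)$.

- $(x,\lambda)\in\mathcal A$ if for every $\nu$ some $x'\in[E]\cap B_{L_1h}(x)$ has $(x'-x)\cdot\nu>h(\Psi(x,\nu,\lambda)-\eta)$.
- $(x,\lambda)\in\mathcal B$ if for every $\nu$ some $x'\in[E^c]\cap B_{L_1h}(x)$ has $(x'-x)\cdot\nu<h(\Psi(x,\nu,\lambda)+\eta)$.

Both sets are open, because the sphere is compact. Membership in $\mathcal A$ persists when $\lambda$ decreases, and membership in $\mathcal B$ persists when $\lambda$ increases.

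We claim that $\mathcal A\cup\mathcal B=\mathbb R^d\times\mathbb R$. Suppose that at $(x,\lambda)$ the first condition fails for $\nu$ and the second for $\nu'$. Set
$$\xi=\Psi(x,\nu,\lambda)\,\nu+k\frac{\nu-\nu'}{|\nu-\nu'|},$$
omitting the last term if $\nu=\nu'$. Then $|\xi|<L_1$ and $\xi\cdot\nu\ge\Psi(x,\nu,\lambda)$. Moreover
$$\xi\cdot\nu'\le\Psi(x,\nu,\lambda)+(M-k/2)|\nu-\nu'|<\Psi(x,\nu',\lambda)+\eta.$$
So $x+h\xi$ lies in neither $[E]$ nor $[E^c]$, which is impossible.

Let $r=\eta h/(2+2\ell)$ and $N=\Lambda(r)$, and consider the open set
$$\mathcal U=(\mathcal A\cup\{\lambda<-N\})\cap(\mathcal B\cup\{\lambda>N\}).$$
Each section $\mathcal U_x$ is the intersection of two nonempty open intervals covering $\mathbb R$, so it is a nonempty interval. For large $|x|$ it equals $(-\infty,-N)$ if $E$ is bounded, and $(N,\infty)$ otherwise. A partition of unity gives a continuous $g$, constant outside a ball, with graph in $\mathcal U$. By compactness, the graph of $g+\sigma$ also lies in $\mathcal U$ for small $\sigma$. Lemma 2(b) or its dual gives the first assertion.

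For the second, write $g$ for $g+\sigma$, and let $x,\nu,v$ be as in (C+). Let $\tilde x$ maximize $g$ on $\overline B_{2r}(x)$. Lemma 2(a) gives $g(\tilde x)\ge-N$, so $(\tilde x,g(\tilde x))\in\mathcal A$. Also $\Psi(\tilde x,\nu,g(\tilde x))\ge v-2\ell r$. We obtain $x'\in[E]$ with $|x'-x|\le L_1h+2r\le Lh$ and
$$(x'-x)\cdot\nu\ge h(v-2\ell r-\eta)-2r\ge h(v-\varepsilon).$$
Condition (C−) is dual. ∎

For $0<\delta\le1$ define
$$c=c(\delta)=1+\sup\{|\Phi(x,t,\nu,\lambda)|:\ |\lambda|\le\Lambda(\delta/4)\},\qquad\tau=\tau(\delta)=\delta/c.$$

**Lemma 6 (growth bound).**

(a) *If $K$ is a subflow and $0\le t-t'\le\tau$, then $K(t)\subset K(t')+\overline B_{4\delta}$.*

(b) *Suppose a chain has $M\ge c$, $Lh\le\delta/2$ and $\varepsilon+L^2h/\delta\le1$. Then $h\le\tau/2$, and $[E_m]\subset[E_k]+\overline B_{4\delta}$ whenever $0\le t_m-t_k\le\tau$. The same inclusion holds for the complements.*

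*Proof.* (a) Suppose that $z\in K(t)$ and $\operatorname{dist}(z,K(t'))>4\delta$. Take $F,g$ from Lemma 3. The function $a=\operatorname{dist}(K(\cdot),[F^c])$ is lower semicontinuous, with $a(t')>2\delta$ and $a(t)=0$. Apply (S1) at the first zero of $a$ after $t'$. This gives $t''\in(t',t)$ such that $a(t'')<\delta$ and $a>0$ on $[t',t'']$.

Since $c(t''-t')\le\delta$, the function $\theta\mapsto a(\theta)+c\theta$ attains its minimum on $[t',t'']$ at some $\theta>t'$. There $0<a(\theta)<\infty$ and $D^-a(\theta)\le-c$. But (S2) gives $D^-a(\theta)\ge1-c$, a contradiction.

(b) The bound on $h$ follows from $L\ge c$. Suppose that $\operatorname{dist}(z,[E_k])>4\delta$. Take $F,g$ from Lemma 3 and put $a_j=\operatorname{dist}([E_j],[F^c])$, so that $a_k>2\delta$.

We claim that $a_{j-1}\ge\delta$ implies $a_j\ge a_{j-1}-ch$. We may assume $a_j<\infty$. Lemma 1 gives $x\in[E_j]$, $y\in[F^c]$ and a unit vector $\nu$ with $y-x=a_j\nu$ and $g_j(x)\ge-\Lambda(\delta/4)$. Apply (C+) with $v=1-c$. First, $a_{j-1}\le a_j+Lh$, so $a_j\ge\delta/2$. Then (3) gives
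$$a_{j-1}\le a_j+h(c-1+\varepsilon)+L^2h^2/\delta\le a_j+ch.$$
This proves the claim. It follows that $a_m>\delta$, so $z\notin[E_m]$. The statement for complements is dual. ∎

By iteration, initially bounded sets remain uniformly bounded on bounded time intervals, in both (a) and (b).

## 5. The main estimate

**Proposition 7.** *Let $0<\delta\le1$ and $0<\Delta<\infty$. Consider a chain with*
$$M\ge40c(\delta)+\ell(\Delta+1),\qquad\varepsilon+L^2h/\delta\le\delta.\tag{4}$$
*If $K$ is a subflow with $\operatorname{dist}(K(0),[E_0^c])\ge\Delta$, then for all $m$*
$$\operatorname{dist}(K(t_m),[E_m^c])\ge e^{-\ell t_m}\Delta-\big(29+(\ell+2)t_m\big)\delta.\tag{5}$$

*Proof.* Put $a(t,m)=\operatorname{dist}(K(t),[E_m^c])$. Condition (4) implies the hypotheses of Lemma 6(b). So $h\le\tau/2$, and increasing either $t$ or $t_m$ by at most $\tau$ lowers $a$ by at most $4\delta$.

One of $K(0)$ and $[E_0^c]$ is bounded, since they are disjoint and $E_0\in\mathfrak M$. It remains uniformly bounded on bounded time intervals. Hence $a(\cdot,m)$ is lower semicontinuous.

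Let $A=20\delta/\tau^2=20c^2/\delta$. By (4), $Ah\le\delta$. Define
$$b_m=\min\{a(t,m)+A(t-t_m)^2:\ t\ge0,\ |t-t_m|\le\tau\}.$$
Define $\beta_m$ by
$$\beta_0=\Delta-4\delta,\qquad\beta_{m-1}=(1+\ell h)\beta_m+(\ell+2)h\delta.$$
Then $\beta_m\ge e^{-\ell t_m}\Delta-(4+(\ell+2)t_m)\delta$. Also $a(t_m,m)\ge b_m$, and (5) is trivial when its right side is nonpositive. So it suffices to prove that
$$\beta_m\ge25\delta\quad\Longrightarrow\quad b_m\ge\beta_m.$$

For $m=0$ this follows from the growth bound. Suppose it first fails at some $m\ge1$. Then $\beta_0\ge\dots\ge\beta_m\ge25\delta$. Moreover $b_k\ge\beta_k$ for $k<m$, while $b_m<\beta_m$. Let $t$ attain the minimum defining $b_m$, and put $r=a(t,m)\le b_m<\Delta$.

We first exclude three positions of $t$.

- If $t=0$, then $t_m\le\tau$, so $b_m\ge a(0,0)-4\delta\ge\beta_0\ge\beta_m$.
- If $t=t_m-\tau$, let $k=\lceil t/h\rceil<m$. Since $A(t-t_k)^2\le5\delta$, we get $b_m=r+20\delta\ge a(t,k)+16\delta\ge b_k\ge\beta_m$.
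- If $t>t_{m-1}+\tau$, then $t-t_m\ge\tau/2$, so $b_m\ge a(t_m,m)-4\delta+5\delta>b_m$.

Each case is contradictory. Thus $t>\max(0,t_m-\tau)$ and $|t-t_{m-1}|\le\tau$. In particular
$$r\ge a(t,m-1)-4\delta\ge b_{m-1}-24\delta\ge\delta.$$
Minimality at $t$ gives
$$D^-a(\cdot,m)(t)\le w:=-2A(t-t_m),\qquad|w|\le40c.$$

Now apply (S2) with the test pair $(E_m,g_m)$. We obtain $x\in K(t)$ and $y=x+r\nu\in[E_m^c]$ with $\Phi(x,t,\nu,g_m(y))\le w$. By (Φ2),
$$\Phi(y,t_m,\nu,g_m(y))\le v:=w+\ell(r+\tau),$$
and $|v|\le M$ by (4). Condition (C−), together with (3) and (4), gives
$$a(t,m-1)\le r+h(v+\varepsilon)+\frac{L^2h^2}{2r}\le r+hv+h\delta.$$
Using $r\le b_m$, $\tau\le\delta$ and $Ah\le\delta$, we conclude that
$$\begin{aligned}b_{m-1}&\le a(t,m-1)+A(t-t_m+h)^2\\&\le b_m+h(v-w)+h\delta+Ah^2\\&\le(1+\ell h)b_m+(\ell+2)h\delta<\beta_{m-1}.\end{aligned}$$
This is a contradiction. ∎

**Proof of Theorem A(i).** By duality we may assume that $K(0)$ is compact. Empty sets stay empty by Lemma 6, so we may also assume that $D=\operatorname{dist}(K(0),H(0))\in(0,\infty)$. Let
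$$E_0=\{x:\operatorname{dist}(x,K(0))<D/2\}.$$

Fix $t>0$ and $\delta\in(0,1]$. Put $\Delta=D/2$ and $\varepsilon=\delta/2$. Choose $M$ as in (4), then $L$ from Lemma 5, and then $h=t/m$ so small that (4) holds. Lemma 5 gives a chain starting from $E_0$. By Proposition 7 and its dual, both $\operatorname{dist}(K(t),[E_m^c])$ and $\operatorname{dist}(H(t),[E_m])$ are at least
$$q=e^{-\ell t}D/2-(29+(\ell+2)t)\delta.$$

For small $\delta$ we have $q>0$, so $K(t)\subset[E_m]$ and $H(t)\subset[E_m^c]$. By connectedness, every segment from $K(t)$ to $H(t)$ meets $[E_m]\cap[E_m^c]$. Its length is therefore at least $2q$. Let $\delta\to0$. ∎

## 6. Existence and the error estimate

Call a sequence of infinite chains $(E_m^n,g_m^n)_m$ *fine* if

- $M_n\to\infty$, $\varepsilon_n\to0$ and $L_n^2h_n\to0$;
- there is a fixed ball containing, for each $n$, either $E_0^n$ or its complement.

By Lemma 5, fine sequences exist from any initial set. The *upper limit* of a fine sequence is the closed set of all subsequential limits of points $(x_n,m_nh_n)$ with $x_n\in[E^n_{m_n}]$.

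**Proposition 8.** *The upper limit $K$ of a fine sequence is a subflow. If a closed set contains every $[E_0^n]$, it contains $K(0)$.*

*Proof.* For each fixed $\delta$, Lemma 6(b) applies for large $n$. This gives the assertion about $K(0)$. It also gives $K(t)\subset K(t')+\overline B_{4\delta}$ for $0\le t-t'<\tau(\delta)$, and hence (S1).

Let $g\in\partial J(F)$, $Z=[F^c]$ and $a=\operatorname{dist}(K(\cdot),Z)$. Suppose that $t>0$ and $0<a(t)<\infty$. Put $a_n(k)=\operatorname{dist}([E_k^n],Z)$.

We first check compactness. If $Z$ is unbounded, it contains the exterior of a ball. Then only finitely many $E_0^n$ are unbounded, since otherwise Lemma 6(b) for complements would force $K(t)$ to contain the exterior of a ball too. So either $Z$ is compact, or the sets $[E_k^n]$ with $kh_n\le t+1$ and $n$ large are uniformly bounded. In both cases the nearest pairs $(x,y)\in K(t)\times Z$ form a nonempty compact set. Also, along any subsequence,
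$$k_nh_n\to t'\le t\quad\Longrightarrow\quad\liminf a_n(k_n)\ge a(t').\tag{6}$$
By approximating a nearest point of $K(t)$ and passing to a subsequence, we find $m_n$ with $m_nh_n\to t$ and $a_n(m_n)\to a(t)$.

Suppose (S2) fails. Then there are $v<v'$ such that
$$D^-a(t)<v<v'<\Phi\Big(x,t,\frac{y-x}{|y-x|},g(y)\Big)\quad\text{for every nearest pair }(x,y).$$
Choose $\theta\in(0,t)$ such that $a(t')-vt'>a(t)-vt$ for all $t'\in[\theta,t)$. Let $k_n$ minimize $a_n(k)-vkh_n$ over $\theta\le kh_n\le m_nh_n$. By (6), $k_nh_n\to t$ and $a_n(k_n)\to a(t)$. Thus $k_n-1$ is a competitor for large $n$, and
$$a_n(k_n-1)\ge a_n(k_n)-vh_n.\tag{7}$$

Lemma 1 gives $x_n\in[E^n_{k_n}]$ and $y_n=x_n+a_n(k_n)\nu_n\in Z$, with $|\nu_n|=1$ and $g^n_{k_n}(x_n)\ge g(y_n)$. Along a subsequence, $(x_n,y_n)$ converges to a nearest pair. By (Φ1), for large $n$,
$$\Phi(x_n,k_nh_n,\nu_n,g^n_{k_n}(x_n))\ge v'.$$
Now (C+) and (3) give $a_n(k_n-1)\le a_n(k_n)-v'h_n+o(h_n)$. This contradicts (7). ∎

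**Proof of Theorem A(ii).** For each $s$, take a fine sequence starting from $\{u_0>s\}$. Let $K^s$ be its upper limit, and $H^s$ the upper limit of the complementary chains. Then $K^s\cup H^s=\mathbb R^d\times[0,\infty)$. By Proposition 8, $K^s$ is a subflow and $H^s$ is a dual subflow, with
$$K^s(0)\subset\{u_0\ge s\},\qquad H^s(0)\subset\{u_0\le s\}.$$
If $s'<s$, the sets $\{u_0\ge s\}$ and $\{u_0\le s'\}$ are disjoint and one of them is compact. Part (i) therefore gives $K^s\cap H^{s'}=\emptyset$. Also $K^s=\emptyset$ for $s>\max u_0$, and $H^s=\emptyset$ for $s<\min u_0$.

Define $u(x,t)=\sup\{s:(x,t)\in K^s\}$. Then
$$\{u>s\}\subset K^s\subset\{u\ge s\},\qquad\{u<s\}\subset H^s\subset\{u\le s\}.$$
So $\{u\ge s\}=\bigcap_{s'<s}K^{s'}$ and $\{u\le s\}=\bigcap_{s'>s}H^{s'}$ are closed. Hence $u$ is continuous. The same inclusions give $u(\cdot,0)=u_0$.

We show that $\{u\ge s\}$ is a subflow. Let $Q_j=\overline B_j\times[0,j]$. The compact set $Q_j\cap\{u\ge s\}$ misses $H^{s-1/j}$, and the compact set $Q_j\cap\{u\le s-2/j\}$ misses $K^{s-1/j}$. Therefore any chain $(E^j_m)_m$ taken far enough along the sequence for the level $s-1/j$ satisfies, for $(x,t)\in Q_j$,
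$$u(x,t)\ge s\ \Longrightarrow\ x\in[E^j_{\lfloor t/h_j\rfloor}]\ \Longrightarrow\ u(x,t)>s-2/j.$$
We can choose these chains so that they form a fine sequence. Its upper limit is $\{u\ge s\}$, which is thus a subflow. Dually, $\{u\le s\}$ is a dual subflow. So $u$ is a solution.

Let $u$ and $\tilde u$ be solutions with $u_0\le\tilde u_0$. Applying (i) to $\{u\ge s\}$ and $\{\tilde u\le s'\}$ for all $s'<s$ gives $u\le\tilde u$. This proves uniqueness and monotonicity. With $\tilde u=u$, the distance estimate in (i) gives the modulus of continuity. Finally, a subflow starting inside $\{u_0\ge s\}$ misses $\{u\le s'\}$ for every $s'<s$, so it lies in $\{u\ge s\}$. ∎

**Corollary 9.** *Let $C_T=e^{\ell T}(30+(\ell+2)T)$ and $0<\delta\le1$. Consider a chain that satisfies (4) with $\Delta=C_T\delta$, and such that $\{u_0>s\}\subset E_0\subset\{u_0\ge s\}$. Then, for $t_m\le T$,*
$$u(\cdot,t_m)\ge s-\omega(C_T\delta)\ \text{ on }[E_m],\qquad u(\cdot,t_m)\le s+\omega(C_T\delta)\ \text{ on }[E_m^c].\tag{8}$$

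*Proof.* If $s'>s+\omega(\Delta)$, then $\operatorname{dist}(\{u_0\ge s'\},[E_0^c])\ge\Delta$. Apply Proposition 7 to $K=\{u\ge s'\}$. The right side of (5) is positive, so $u(\cdot,t_m)<s'$ on $[E_m^c]$. The other inequality is dual. ∎

**Proof of Theorem B.** Take $\delta=4r$ and $M=40c(\delta)+\ell(C_T+1)$. Since $\Lambda\ge1$, Lemma 4 shows that the ATW sequence is a chain with $\varepsilon=0$ and $L\le C\Lambda(r)$, where $C=C(T,\psi,f)$. We may assume $C\ge4C_T$. The condition $C\Lambda(r)\sqrt h\le r$ gives $L^2h\le\delta^2$, so (4) holds. Apply Corollary 9. ∎

## 7. Stability

The perimeters $J_n$ need not be coercive in any sense. The compactness we need comes from Lemma 1.

**Lemma 10.** *Let $J_n$ and $J$ be as in Theorem C, and let $g$ be continuous and constant outside a ball. Suppose that $g+\sigma\in\partial J_n(E^{n,\sigma})$ for $0<\sigma<\sigma_0$, and that all the sets $E^{n,\sigma}$ agree outside a fixed ball. Then, for some $\sigma$ and along a subsequence, $|E^{n,\sigma}\triangle E|\to0$ for a set $E$ with $g+\sigma\in\partial J(E)$.*

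*Proof.* Let $\omega_g$ be the modulus of continuity of $g$. By Lemma 1,
$$x\in[E^{n,\sigma}],\quad y\in[(E^{n,\sigma'})^c]\quad\Longrightarrow\quad\sigma'-\sigma\le\omega_g(|x-y|).$$
Put $w_n(x)=\inf\{\sigma:x\in[E^{n,\sigma}]\}$, with $\inf\emptyset=\sigma_0$. The implication shows that $w_n$ has modulus of continuity $\omega_g$, and that
$$\{w_n<\sigma\}\subset E^{n,\sigma}\subset\{w_n\le\sigma\}.$$
The $w_n$ equal a common constant outside a fixed ball, so a subsequence converges uniformly to some $w$. Choose $\sigma\in(0,\sigma_0)$ with $|\{w=\sigma\}|=0$. Then $|E^{n,\sigma}\triangle E|\to0$ for $E=\{w<\sigma\}$.

Given a competitor $E'$, test the minimality of $E^{n,\sigma}$ with a recovery sequence for $E'$. Since $g$ is bounded, the Γ-liminf inequality gives
$$J(E')\ge J(E)+\int(g+\sigma)(\chi_{E'}-\chi_E).$$
Taking $E'=\emptyset$ or $E'=\mathbb R^d$ shows that $J(E)<\infty$. ∎

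**Proof of Theorem C.** By Theorem A and Lemma 6(a), the $u_n$ are uniformly bounded and equicontinuous on $\mathbb R^d\times[0,T]$, and they equal a common constant outside a fixed ball. It suffices to show that any uniform subsequential limit $\bar u$ equals $u$.

Fix $s\in\mathbb R$ and $\delta\in(0,1]$. Put $\Delta=C_T\delta$ and $\varepsilon=\delta/4$. Take $M$ as in (4) and $L$ from Lemma 5. Choose $h$ so small that (4) holds with $2\varepsilon$ and $L+\varepsilon$ in place of $\varepsilon$ and $L$.

Start from $E_0=E_0^n=\{u_0>s\}$. Given $E_{m-1}$, apply Lemma 5 to it at time $t_m$. The resulting $g$ is the same for $J$ and all $J_n$. After passing to a subsequence, Lemma 10 gives $g_m$, $E_m^n$ and $E_m$ with
$$g_m\in\partial J_n(E_m^n),\qquad g_m\in\partial J(E_m),\qquad|E_m^n\triangle E_m|\to0.$$
By Lemma 5, all these pairs are steps from $E_{m-1}$. Repeat the construction while $t_m\le T$. Then $(E_m,g_m)_m$ is a chain for $J$.

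For $E\in\mathfrak M$ and $r>0$, the function $x\mapsto|E\cap B_r(x)|$ has a positive lower bound on $[E]$. Hence, for large $n$,
$$[E_m]\subset[E_m^n]+\overline B_r,\qquad[E_m^c]\subset[(E_m^n)^c]+\overline B_r.\tag{9}$$
Taking $r=\varepsilon h$, we see that for large $n$ the sequence $(E_m^n,g_m)_m$ is a chain for $J_n$, with parameters $2\varepsilon$ and $L+\varepsilon$.

Corollary 9 now gives (8) for $u$ and $E_m$, and also for $u_n$ and $E_m^n$. Letting $n\to\infty$ and using (9), we obtain (8) for $\bar u$ and $E_m$.

Suppose that $u(x,t)\ne\bar u(x,t)$, and take for $s$ the midpoint of these two values. Let $m=\lfloor t/h\rfloor$, and note that $h\le\delta^2$. For small $\delta$, one of $u(x,t_m)$ and $\bar u(x,t_m)$ exceeds $s+\omega(C_T\delta)$, and the other is below $s-\omega(C_T\delta)$. By (8), $x$ lies in neither $[E_m]$ nor $[E_m^c]$, which is impossible. ∎

The estimate in Theorem B is uniform in $n$. So the ATW schemes for $J_n$ converge to the flow of $J$ as $n\to\infty$ and $h\to0$, with no relation required between $n$ and $h$.

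## 8. Consistency and two applications

**Proposition 11.**

(a) *Let $D(t)$, $0\le t\le T$, be closed domains whose compact $C^1$ boundaries move in a $C^1$ way. Suppose there are $g_t\in\partial J(D(t))$ with $V\le-\Phi(x,t,\nu,g_t(x))$ on $\partial D(t)$. Then $D$, extended by $\emptyset$ for $t>T$, is a subflow.*

(b) *Let $J=P_\phi$ with $\phi\in C^2(\mathbb R^d\setminus\{0\})$, and suppose that $|\Phi|\le C(1+|\lambda|)$. Then the solution $u$ is a viscosity solution, in the usual sense, of*
$$u_t+|\nabla u|\,\Phi\Big(x,t,-\frac{\nabla u}{|\nabla u|},\operatorname{div}\big(\nabla\phi(-\nabla u)\big)\Big)=0.$$

*Proof.* (a) Property (S1) is clear. In the setting of (S2), Lemma 1 gives a nearest pair $(x,y)$ with $g_t(x)\ge g(y)$. The vector $\nu=(y-x)/|y-x|$ is the outer normal at $x$. Following this boundary point backward in time gives $a(t')\le a(t)+(t-t')V+o(t-t')$. Hence $D^-a(t)\ge-V\ge\Phi(x,t,\nu,g(y))$.

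(b) Here $d_F$ denotes the Euclidean signed distance. Let $F$ have smooth compact boundary, and let $0\le\eta\le1$ be a cutoff that is supported near $\partial F$ and equals $1$ in a neighborhood of it. The field $X=\eta\nabla\phi(\nabla d_F)$ satisfies $X\cdot p\le\phi(p)$ for all $p$, with equality on $\partial F$ for $p=\nu_F$. By the divergence theorem, $\operatorname{div}X\in\partial P_\phi(F)$. On $\partial F$ this function is the anisotropic mean curvature $\kappa_\phi(F,\cdot)$.

By duality it suffices to prove that $u$ is a subsolution. Let $\zeta$ be smooth, and let $u-\zeta$ have a strict local maximum equal to $0$ at $(x_0,t_0)$, with $t_0>0$. Put $s=u(x_0,t_0)$ and $K=\{u\ge s\}$. By the standard equivalent form of the definition ([BG], [G, §2.2]), we must prove the differential inequality when $\nabla\zeta\ne0$, and $\zeta_t\le0$ when $\nabla\zeta=0$ and $\nabla^2\zeta=0$. All derivatives are taken at $(x_0,t_0)$.

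Consider the second case. We may take $\Lambda(r)=1+C'/r$, so $\tau(\delta)\ge c_0\delta^2$ for some $c_0>0$. Lemma 6 gives $x_\delta\in\overline B_{4\delta}(x_0)$ with $\zeta(x_\delta,t_0-c_0\delta^2)\ge s$. Taylor expansion as $\delta\to0$ yields $\zeta_t\le0$.

In the first case let $\nu=-\nabla\zeta/|\nabla\zeta|$. Choose a small smooth open set $O\subset\{\zeta(\cdot,t_0)<s\}$ that agrees with this sublevel set near $x_0$. Then $\overline O\cap K(t_0)=\{x_0\}$. For small $r$, test with $F=\{d_O>-r\}$. The only nearest pair at time $t_0$ is $(x_0,x_0+r\nu)$, so (S2) gives
$$D^-a(t_0)\ge\Phi\big(x_0,t_0,\nu,\kappa_\phi(F,x_0+r\nu)\big).$$
Take times $\theta_j\uparrow t_0$ realizing $D^-a(t_0)$, and points $x_j\in K(\theta_j)$ nearest to $[F^c]$. Since $\limsup a(\theta_j)\le r$, we have $x_j\to x_0$ and $a(\theta_j)=r+d_O(x_j)$. Moreover
$$0\le\zeta(x_j,\theta_j)-s=(|\nabla\zeta|+o(1))\,d_O(x_j)-(\zeta_t+o(1))(t_0-\theta_j).$$
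Hence $D^-a(t_0)\le-\zeta_t/|\nabla\zeta|$. Combine the two bounds and let $r\to0$. ∎

**Nonlinear laws with arbitrary anisotropy.** Let $\phi$ be any convex anisotropy that is positive on the sphere. By Theorem A, the law $V=-\psi(\nu)G(\kappa_\phi)$ is well posed for every continuous $\psi>0$ and every continuous nondecreasing $G$. If smooth convex anisotropies $\phi_n$ converge to $\phi$ uniformly on the sphere, then
$$(1-o(1))P_\phi\le P_{\phi_n}\le(1+o(1))P_\phi,$$
so Theorem C applies. When $G$ has at most linear growth, Proposition 11 shows that our solution is the limit of the usual viscosity solutions for every such regularization.

**The flows of [CMP12].** The smoothed energies of [CMP12] are averages $\int\mathcal E_r\,d\mu(r)$. Let $J_n=\int\mathcal E_r\,d\mu_n(r)$, where $\mu_n$ is a probability measure on $[\rho_n,\rho]$ and $\rho_n\uparrow\rho$. The quantity
$$2r\mathcal E_r(E)=|\{x:\operatorname{dist}(x,[E])<r,\ \operatorname{dist}(x,[E^c])<r\}|$$
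is nondecreasing and left-continuous in $r$. Hence
$$\frac{\rho_k}{\rho}\,\mathcal E_{\rho_k}\le J_n\le\frac{\rho}{\rho_n}\,\mathcal E_\rho\qquad\text{for }n\ge k.$$
These bounds give a common $\Lambda$. With (J4) and left-continuity, they also give Γ-convergence of $J_n$ to $\mathcal E_\rho$. By Theorem C, the smoothed flows converge to the flow of $\mathcal E_\rho$, as anticipated in [DNV, §2].
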